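\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb,stmaryrd,hyperref}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Nc}[1]{\mathbf{N}_{#1,\mathrm{c}}}
\newcommand{\Pol}[1]{\mathbf{P}_{#1}}
\newcommand{\qq}[1]{\llbracket #1\rrbracket}
\newcommand{\rr}{\mathbin{\llcorner}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\pr}{pr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Polyhedral Approximation\\ of Normal Currents in Banach Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

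\begin{document}
\maketitle

\begin{abstract}
All compactly supported normal currents in a Banach space are limits of
polyhedral chains of bounded mass if and only if the space is finite
dimensional. For every $k\geq 2$, Hilbert space contains a compact set that
carries a nonzero normal $k$-cycle, although none of its nonzero normal
$k$-currents is such a limit or a flat chain.
\end{abstract}

\tableofcontents

\section{Introduction}

In the theory of Federer and Fleming \cite{FF}, normal currents have two
descriptions. They are defined as functionals of finite mass and finite boundary
mass, and they turn out to be limits of polyhedra: every compactly supported
normal current in $\R^n$ is the flat limit of real polyhedral chains of bounded
mass, see 4.2.24 in \cite{Fe}. Both descriptions have been taken as a starting
point in infinite dimensions. The first leads to the metric currents of Ambrosio
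and Kirchheim \cite{AK}. The second leads to the flat chains of Adams \cite{Ad}
and De Pauw and Hardt \cite{DH}, and to the normal chains of De Pauw, Hardt and
Pfeffer \cite{DHP}.

In this paper we decide whether the approximation theorem that links the two
descriptions holds in Banach spaces. For $1$-dimensional currents it does, by the
decomposition into curves of Paolini and Stepanov \cite{PS1,PS2}; see also
Section 5 of \cite{BCTVW}. For rectifiable chains and integral currents there are
strong approximation theorems in every dimension \cite{DP,BWY,St}. For normal
currents of dimension $k\geq2$ the question has, to our knowledge, remained open.
The closest result is Theorem 5.3 of Schioppa \cite{Sc}, which assumes the bounded
approximation property and approximates by currents on finite cube complexes,
with no restriction on the dimension of the cubes.

A related question comes from the flat chain conjecture. Alberti, Bellettini,
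Marchese and Tak\'a\v{c} \cite{ABMT} recently found metric currents of finite mass
in $\R^n$ that are not flat chains. Bouafia and De Pauw \cite{BD} showed that the
flat chains in $\R^n$ are exactly the \textit{nuclear} currents, and proposed
nuclearity as an axiom in general metric spaces. Examples in $\R^n$ cannot be
normal, by Theorem 11.1 in \cite{AK}. We show that in infinite dimensions they
can even be cycles. The definitions are recalled in Section \ref{sec-prelim}.

\medskip
Let $X$ be a real Banach space. We write $\Nc{k}(X)$ for the normal $k$-currents
with compact support and $\Pol{k}(X)$ for the real polyhedral $k$-chains. For
$T\in\Nc{k}(X)$ put
\[
\F(T)=\inf\{\M(T-\partial S)+\M(S) : S\in\Nc{k+1}(X)\}.
\]
If no bound on the masses is required, approximation is always possible, with no
hypothesis on $X$.

\begin{proposition}[$\F$-Approximation]\label{prop-F}
Let $k\geq0$, let $X$ be a Banach space, and let $T\in\Nc{k}(X)$. For each $\e>0$
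some $P\in\Pol{k}(X)$ supported in the $\e$-neighborhood of $\spt(T)$ satisfies
$\F(T-P)<\e$.
\end{proposition}

This does not make $T$ a flat chain in the sense of \cite{Ad,DH}, because the
currents $S$ in the definition of $\F$ need not be polyhedral. To ask for a mass
bound in the weakest form, we allow arbitrary rectifiable currents as
approximants, use weak convergence, and put no condition on the boundaries.

\begin{definition}
A $k$-current in a complete metric space $Y$ is \textit{$\M$-approximable in $Y$}
if it is the weak limit of a sequence of rectifiable $k$-currents in $Y$, with
real multiplicities, whose masses are bounded.
\end{definition}

\begin{theorem}[Failure of $\M$-Approximation]\label{thm-Banach}
Let $X$ be an infinite dimensional Banach space.
\begin{itemize}
\item[(1)] For every $k\geq3$ some cycle in $\Nc{k}(X)$ is not $\M$-approximable
in $X$.
\item[(2)] The same holds for $k=2$ if, for some $p\in[1,\infty]$, the space $X$
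contains uniformly isomorphic and uniformly complemented copies of the spaces
$\ell_p^n$.
\item[(3)] For every $k\geq4$ some cycle in $\Nc{k}(X)$ is neither a flat chain
nor nuclear.
\end{itemize}
\end{theorem}

Thus the polyhedral approximation theorem characterizes the finite dimensional
Banach spaces, and so does the theorem that normal currents are flat chains.

The reason is that the mass of a metric current measures its tangent $k$-vector
in an injective tensor norm, whereas polyhedral chains pay the projective norm.
The two norms are comparable on simple $k$-vectors, so the difference is invisible
for integral currents and for $k=1$. Comparing them on all $k$-vectors is an
alternating version of a problem of Grothendieck, solved by Pisier \cite{Pi83} for
two factors and by John \cite{Jo} for three or more.

The cycles in Theorem \ref{thm-Banach} come from the uniform boundedness
principle. That leaves room for two weaker positive statements. A normal current
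might become approximable in a larger space, such as $\ell_\infty$. Or a set that
carries a nonzero normal current might at least carry some nonzero normal flat
chain of the same dimension. Our main theorem excludes both, for all $k\geq2$.

To prove it, we start with an infinite torus and a constant $2$-vector $\tau$ of
finite injective norm and infinite projective norm. The torus also carries many
rectifiable currents, and we remove them by passing to a tower of circle bundles
whose curvature forms span the annihilator of $\tau$. We embed the tower so that
motion along the fibers has infinite speed. As in the work of Williams \cite{Wi} on
Carnot groups, normal currents then vanish on the connection forms and on their
differentials. This leaves only the multiples of $\tau$.

\begin{theorem}[Purely Non-Flat Cycles]\label{thm-main}
Let $k\geq2$ and let $X=\ell_2$ or $X=c_0$. There is a compact set $Z\subset X$
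with the following properties.
\begin{itemize}
\item[(1)] $Z$ carries a normal $k$-cycle that is not the boundary of any normal
current in $Z$.
\item[(2)] No nonzero normal $k$-current supported in $Z$ is $\M$-approximable, a
flat chain, or nuclear in $X$.
\end{itemize}
If $X=c_0$, then {\rm(2)} remains true with $X$ replaced by any complete metric
space that contains $Z$ isometrically.
\end{theorem}

In particular, the $k$-th homology of the normal currents on $Z$ is nonzero, but no
nonzero class is represented by a flat chain. The proof also shows that the
compactness theorem for normal currents fails within the class of nuclear currents
(Corollary \ref{cor-compactness}). The last assertion of the theorem is false for
$X=\ell_2$ and $k=2$, by Grothendieck's inequality (Corollary \ref{cor-GT}).

We do not know whether Theorem \ref{thm-Banach}(1) holds for $k=2$ in every
infinite dimensional space, for instance in those of \cite{Pi83}, nor whether part
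(3) always holds for $k=2,3$. For spaces with the bounded approximation property,
Corollary \ref{cor-criterion} reduces the first question to a linear one.

\section{Preliminaries}\label{sec-prelim}

Throughout, $Y$ is a complete metric space and $X$ is a real Banach space. Closed
balls are written $B(x,r)$, and $A_\e$ is the open $\e$-neighborhood of a set $A$.
The norm of $\ell_p$ is $|\cdot|_p$, and $p'$ is the conjugate exponent.

\subsection{Metric Currents}

We use the theory of \cite{AK}. A \textit{$k$-current} in $Y$ is a multilinear
functional $T(f,\pi_1,\dots,\pi_k)$ of a bounded Lipschitz function $f$ and
Lipschitz functions $\pi_i$, with three properties. It is continuous under
pointwise convergence of the $\pi_i$ with bounded Lipschitz constants. It vanishes
if some $\pi_i$ is constant on a neighborhood of $\{f\neq0\}$. Finally,
\begin{equation}\label{eq-mass}
|T(f,\pi_1,\dots,\pi_k)|\leq\prod_{i=1}^k\Lip(\pi_i)\int|f|\,d\mu
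\end{equation}
for some finite tight Borel measure $\mu$. The least such measure is $\|T\|$, its
support is $\spt(T)$, and the \textit{mass} is $\M(T)=\|T\|(Y)$. The $k$-currents
form a Banach space under $\M$. \textit{Weak convergence} means convergence on
every tuple $(f,\pi_1,\dots,\pi_k)$.

By \eqref{eq-mass}, $T$ extends to bounded Borel functions $f$. This defines the
restriction $T\rr A$ to a Borel set $A$, of mass $\|T\|(A)$. An $L$-Lipschitz map
$\varphi$ gives a push-forward with $\M(\varphi_\#T)\leq L^k\M(T)$. Currents
supported in a closed set $Z\subset Y$ are identified with currents in $Z$. The
\textit{boundary} is the functional
\[
\partial T(f,\pi_1,\dots,\pi_{k-1})=T(1,f,\pi_1,\dots,\pi_{k-1}).
\]
We call $T$ \textit{normal} if $k=0$ or $\partial T$ is a current, and a
\textit{cycle} if $\partial T=0$. We put $\N(T)=\M(T)+\M(\partial T)$.

We need the following results from \cite{AK}.
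\begin{itemize}
\item[(a)] Currents are alternating in the $\pi_i$ and obey the product and chain
rules. Continuity persists if, in addition, $f$ converges in $L^1(\|T\|)$
(Theorem 3.5).
\item[(b)] A sequence of normal currents with bounded $\N$ and supports in a fixed
compact set has a subsequence that converges weakly to a normal current
(Theorem 5.2).
\item[(c)] If $T$ is normal, so is $T\rr B(x,r)$ for almost every $r$ (Lemma 5.3).
\item[(d)] In a finite dimensional normed space, compactly supported normal
currents correspond bijectively to classical normal currents (Theorem 11.1).
\end{itemize}

\subsection{Flat Chains and Nuclear Currents}

A $k$-current $R$ is \textit{rectifiable} if $\|R\|$ is concentrated on a countably
$\mathcal H^k$-rectifiable set and vanishes on $\mathcal H^k$-null sets. This class
is closed under restrictions, Lipschitz push-forwards and limits in mass. In a
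Banach space it contains $\Pol{k}(X)$, the real span of the oriented affine
$k$-simplices.

We call a $k$-current $T$ a \textit{flat chain} if $T=R+\partial S$ with $R$ and
$S$ rectifiable. Suppose that $T$ is the weak limit of polyhedral chains that are
Cauchy for Whitney's flat norm, in which only polyhedral fillings are allowed.
Summing the differences along a rapidly converging subsequence shows that $T$ is a
flat chain. So our definition includes all currents induced by real flat chains
in the sense of \cite{Ad,DH}.

Following \cite{BD}, a current is \textit{nuclear} if it can be written as
\begin{equation}\label{eq-nuclear}
T(f,\pi_1,\dots,\pi_k)=\sum_{m}\alpha_m(f)\prod_{i=1}^k\beta_{m,i}(\pi_i),
\qquad \sum_m\|\alpha_m\|\prod_{i=1}^k\|\beta_{m,i}\|<\infty,
\end{equation}
where the $\alpha_m$ and $\beta_{m,i}$ lie in the canonical preduals of the bounded
Lipschitz functions and of the Lipschitz functions modulo constants, respectively.
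We only use that they are linear and satisfy
$|\alpha_m(f)|\leq\|\alpha_m\|(\sup|f|+\Lip(f))$ and
$|\beta_{m,i}(\pi)|\leq\|\beta_{m,i}\|\Lip(\pi)$.

\subsection{Homotopies}

Let $A\subset X$ be closed and let $\varphi,\psi\colon A\to X$ be $L$-Lipschitz
with $\|\varphi-\psi\|\leq D$. The affine homotopy from $\varphi$ to $\psi$ gives
linear maps $H\colon\Nc{k}(A)\to\Nc{k+1}(X)$ such that
\begin{equation}\label{eq-homotopy}
\psi_\#T-\varphi_\#T=\partial HT+H\partial T,
\qquad \M(HT)\leq(k+1)L^kD\,\M(T).
\end{equation}
For $k=0$ the term $H\partial T$ is absent. The support of $HT$ lies in the union
of the segments $[\varphi(x),\psi(x)]$, $x\in\spt(T)$. If $\varphi$ and $\psi$ are
affine, then $H$ preserves polyhedral chains. (See Section 10 of \cite{AK} and
Section 2 of \cite{We}.)

If $\varphi$ is constant and $\psi$ is the identity, we call $HT$ the
\textit{cone} over $T$. In that case $\varphi_\#T=0$ for $k\geq1$.

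\subsection{Norms on Multivectors}

On the algebraic exterior power $\Lambda^kX$ we use the pairing
$\langle v_1\wedge\dots\wedge v_k,l_1\wedge\dots\wedge l_k\rangle=\det(l_i(v_j))$.
The \textit{injective} and \textit{projective} norms are
\begin{align*}
|\xi|_\e&=\sup\{\langle\xi,l_1\wedge\dots\wedge l_k\rangle :
 l_i\in X^*,\ \|l_i\|\leq1\},\\
|\xi|_\pi&=\inf\Big\{\sum_m\|v_{m,1}\|\cdots\|v_{m,k}\| :
 \xi=\sum_m v_{m,1}\wedge\dots\wedge v_{m,k}\Big\}.
\end{align*}
The first does not change when $X$ is enlarged, but the second may decrease. The
dual of $|\cdot|_\pi$ is the usual norm $\|\omega\|$ of an alternating $k$-linear
form. We also need the part of the projective norm that is seen by operators of
finite rank:
\[
|\xi|_*=\sup|F\xi|_\pi,
\]
where $F$ ranges over the linear maps of norm at most $1$ from $X$ to finite
dimensional normed spaces.

Clearly $|\xi|_\e\leq k!\,|\xi|_\pi$. Conversely,
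\begin{equation}\label{eq-simple}
|\xi|_\pi\leq|\xi|_\e\qquad\text{if $\xi$ is simple.}
\end{equation}
To see this, write $\xi=c\,v_1\wedge\dots\wedge v_k$ with an Auerbach basis $(v_i)$
of the plane of $\xi$, and extend the dual basis by the Hahn--Banach theorem.

Let $E$ be a finite dimensional normed space. Suppose that a current $T$ in $E$
satisfies
$T(f,l_1,\dots,l_k)=\int f\langle\xi,l_1\wedge\dots\wedge l_k\rangle\,d\mu$ for all
linear $l_i$, where $\xi$ is a $\mu$-integrable $k$-vector field. Applying
\eqref{eq-mass} to a countable dense set of tuples of unit functionals gives
\begin{equation}\label{eq-density}
\int|\xi|_\e\,d\mu\leq\M(T).
\end{equation}
Every rectifiable current in $E$ has this form with $\xi$ simple (Theorem 9.1 in
\cite{AK}). Every Lebesgue integrable field $\xi\colon E\to\Lambda^kE$ defines a
current
\[
\qq\xi(f,\pi_1,\dots,\pi_k)
=\int_Ef\,\langle\xi,d\pi_1\wedge\dots\wedge d\pi_k\rangle\,dx,
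\qquad \M(\qq\xi)=\int_E|\xi|_\e\,dx .
\]

If $n$ is a power of $2$, there is an $n\times n$ \textit{Hadamard matrix}
$(h_{ab})$, that is, a matrix with entries $\pm1$ and orthogonal rows. Its bilinear
form has norm $1$ on $\ell_1^n$ and norm $\sqrt n$ on $\ell_2^n$. By the
Riesz--Thorin theorem and H\"older's inequality, for $2\leq p\leq\infty$,
\begin{equation}\label{eq-Hadamard}
\Big|\sum_{a,b}h_{ab}s_at_b\Big|\leq n^{1/p}|s|_{p'}|t|_{p'},
\qquad
\Big|\sum_{a,b}h_{ab}s_at_b\Big|\leq n^{3/2-2/p}|s|_{p}|t|_{p}.
\end{equation}

\subsection{Test Forms}

A \textit{test form} of degree $k\geq1$ on $Y$ is a pair $(\omega,F)$. Here $F$ is a
$1$-Lipschitz map from $Y$ to a finite dimensional normed space $E$, and $\omega$
is a bounded Lipschitz map from $Y$ to the normed space $\mathcal L^k(E)$ of
$k$-linear forms on $E$. We do not require these forms to be alternating. If
$F=\sum_iF_ie_i$ in a basis of $E$, we put
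\[
T(\omega,F)=\sum_{i_1,\dots,i_k}
T\big(\omega(e_{i_1},\dots,e_{i_k}),F_{i_1},\dots,F_{i_k}\big).
\]
This is independent of the basis. Taking suprema over all test forms, we define
\begin{align*}
\M^*(T)&=\sup\{T(\omega,F):\sup\|\omega\|\leq1\},\\
\F^*(T)&=\sup\{T(\omega,F):\sup\|\omega\|+\Lip(\omega)\leq1\}.
\end{align*}
Both quantities depend on the ambient space $Y$, and $\F^*\leq\M^*$.

\begin{lemma}\label{lem-test}
Let $T$ be a $k$-current in $Y$, $k\geq1$. If $T$ is $\M$-approximable, then
$\M^*(T)<\infty$. If $T$ is $\M$-approximable, a flat chain, or nuclear, then
$\F^*(T)<\infty$.
\end{lemma}

\begin{proof}
We claim that every rectifiable $k$-current $R$ satisfies
\begin{equation}\label{eq-rect}
|R(\omega,F)|\leq k!\,\sup\|\omega\|\,\M(R).
\end{equation}
Suppose first that $\omega$ is constant. Represent $F_\#R$ by a simple field $\xi$
and a measure $\mu$. Expanding the determinant and using \eqref{eq-simple} and
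\eqref{eq-density}, we get
\[
|R(\omega,F)|\leq k!\,\|\omega\|\int|\xi|_\pi\,d\mu
\leq k!\,\|\omega\|\,\M(F_\#R)\leq k!\,\|\omega\|\,\M(R).
\]
In general, approximate $\omega$ uniformly by Borel maps that take finitely many
values in $\omega(Y)$, and apply this estimate to the restrictions of $R$ to their
level sets. This proves \eqref{eq-rect}. The first assertion follows by passing to
the weak limit.

Next let $S$ be a rectifiable $(k+1)$-current and let $\Lip(\omega)\leq1$. Give
$\mathcal L^k(E)\oplus E$ the maximum norm. The map $G=(\omega,F)$ into this space
is $1$-Lipschitz, and the constant form
\[
\Omega\big((w_0,v_0),\dots,(w_k,v_k)\big)=w_0(v_1,\dots,v_k)
\]
has norm at most $1$. Since $\partial S(\omega,F)=S(\Omega,G)$, inequality
\eqref{eq-rect} gives
\[
\F^*(R+\partial S)\leq k!\,\M(R)+(k+1)!\,\M(S).
\]

Finally, let $T$ be as in \eqref{eq-nuclear}. The vector
$v_{m,i}=\sum_j\beta_{m,i}(F_j)e_j$ has norm at most $\|\beta_{m,i}\|$, because
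$l(v_{m,i})=\beta_{m,i}(l\circ F)$ for all $l\in E^*$. As
\[
T(\omega,F)=\sum_m\alpha_m\big(\omega(v_{m,1},\dots,v_{m,k})\big),
\]
the second series in \eqref{eq-nuclear} bounds $\F^*(T)$.
\end{proof}

\section{$\F$-Approximation}

This section contains the positive results. To prove Proposition \ref{prop-F} we
cut the current by small balls, as in Lemma 4.1 of \cite{Go}, and replace each piece
by the cone over its boundary. A similar induction on the dimension appears in the
compactness theorem of \cite{Ad}.

\begin{proof}[Proof of Proposition \ref{prop-F}]
We show by induction on $k$ that
\[
T=P+R+\partial S,\qquad \M(R)+\M(S)<\e,
\]
for some $P\in\Pol{k}(X)$, $R\in\Nc{k}(X)$ and $S\in\Nc{k+1}(X)$, all supported in
$\spt(T)_\e$.

Choose $r>0$ with $3r<\e$ and $3r(k+1)\M(T)<\e/2$. Cover $\spt(T)$ by finitely many
balls $B(x_i,r)$ with $x_i\in\spt(T)$. Using (c), cut off successively the part of
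the remaining current that lies in a ball about $x_i$ of suitable radius between
$r$ and $2r$. This gives $T=\sum_iT_i$, where $T_i$ is normal,
$\spt(T_i)\subset B(x_i,2r)$, and $\sum_i\M(T_i)=\M(T)$. Let $C_i$ be the cone
operator with vertex $x_i$ on $B(x_i,3r)$. By \eqref{eq-homotopy},
\[
\sum_i\M(C_iT_i)<\e/2.
\]
If $k=0$, then $T_i-\partial C_iT_i$ is a multiple of the point mass at $x_i$, and
we are done.

Let $k\geq1$ and $0<\delta<r$. By induction,
$\partial T_i=P_i+R_i+\partial S_i$ with $P_i$ polyhedral,
$\M(R_i)+\M(S_i)<\delta$, and all supports in $B(x_i,3r)$. Applying
\eqref{eq-homotopy} to $T_i$ and to $S_i$, we obtain
\[
T_i=C_i\partial T_i+\partial C_iT_i
=C_iP_i+(C_iR_i+S_i)+\partial(C_iT_i-C_iS_i).
\]
Now sum over $i$. The number of pieces does not depend on $\delta$, so the currents
$C_iR_i$, $S_i$ and $C_iS_i$ have total mass less than $\e/2$ when $\delta$ is
small.
\end{proof}

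A Banach space has the \textit{bounded approximation property} if, for some
$\lambda\geq1$, its identity can be approximated uniformly on each compact set by
finite rank operators of norm at most $\lambda$. The reduction to finite dimensions
in the next proof is the one used in \cite{PS1,DP,Sc}.

\begin{proposition}\label{prop-positive}
Let $k\geq1$ and let $X_0\subset X$ be a closed subspace with the bounded
approximation property. Suppose that $|\xi|_\pi\leq C|\xi|_\e$ for all
$\xi\in\Lambda^kX_0$, where the projective norm is computed in $X$. Then every
$T\in\Nc{k}(X_0)$ is the $\F$-limit of a sequence in $\Pol{k}(X)$ with bounded
masses.
\end{proposition}

\begin{proof}
Let $u\colon X_0\to X_0$ have finite rank, with $\|u\|\leq\lambda$ and
$\|u(x)-x\|\leq\delta$ on $\spt(T)$. Then $\M(u_\#T)\leq\lambda^k\M(T)$, and
$\F(T-u_\#T)\leq(k+1)\lambda^k\delta\,\N(T)$ by \eqref{eq-homotopy}. It therefore
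suffices to treat a current $T$ in a finite dimensional subspace $E\subset X_0$,
provided that the mass bound does not depend on $E$.

Choose finitely many elements of the $|\cdot|_\e$-unit ball of $\Lambda^kE$ whose
convex hull contains $2/3$ times that ball. Decompose each of them into simple
$k$-vectors of $X$ at cost at most $4C/3$. The vectors used, together with $E$, span
a finite dimensional space $E'$. With the projective norm of $E'$ we have
$|\xi|_\pi\leq2C|\xi|_\e$ on $\Lambda^kE$.

Convolve $T$ with a smooth probability density on $E'$ supported near $0$. This
does not increase the mass, and by \eqref{eq-homotopy} it changes $T$ arbitrarily
little in $\F$. By (d) the result is $\qq\xi$ for a smooth compactly supported field
$\xi\colon E'\to\Lambda^kE$, and $\int|\xi|_\pi\leq2C\,\M(T)$.

Approximate $\xi$ in $L^1$ by a step function, decompose its values into simple
$k$-vectors, and approximate its level sets by disjoint unions of small
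parallelepipeds. In this way $\xi$ is approximated in $L^1$ by finite sums of fields
$\chi_Q\,v_1\wedge\dots\wedge v_k$, where $Q\subset E'$ is a parallelepiped having
$v_1,\dots,v_k$ among its edge directions, and
\[
\sum\|v_1\|\cdots\|v_k\|\operatorname{vol}(Q)\leq2C\,\M(T)+1.
\]
By Fubini's theorem, $\qq{\chi_Q\,v_1\wedge\dots\wedge v_k}$ is an average of
translates of one polyhedral $k$-chain of mass at most
$k!\,\|v_1\|\cdots\|v_k\|\operatorname{vol}(Q)$. Translation is $\F$-continuous by
\eqref{eq-homotopy}, so the Riemann sums of this average converge in $\F$. We obtain
polyhedral approximations of $T$ of mass at most $k!\,(2C\,\M(T)+1)$.
\end{proof}

\begin{corollary}\label{cor-GT}
Regard $\ell_2$ as a linear subspace of $\ell_\infty$ by an isometric embedding.
Then every $T\in\Nc{2}(\ell_2)$ is the $\F$-limit of a sequence in
$\Pol{2}(\ell_\infty)$ with bounded masses.
\end{corollary}

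\begin{proof}
Write $\xi\in\Lambda^2\ell_2$ as $\sum_i\lambda_i\,x_i\wedge y_i$, where the vectors
$x_i,y_i$ together are orthonormal. Then $|\lambda_i|\leq|\xi|_\e$. Each coordinate
of $\ell_\infty$ is a functional of norm at most $1$ on $\ell_2$, so
$\sum_ix_i^2\leq1$ and $\sum_iy_i^2\leq1$ coordinatewise. Grothendieck's inequality
(see \cite{Pi12}) states that every bounded bilinear form $\omega$ on $\ell_\infty$
satisfies
\[
\Big|\sum_i\omega(a_i,b_i)\Big|\leq
K_G\|\omega\|\,\Big|\sum_ia_i^2\Big|_\infty^{1/2}\,
\Big|\sum_ib_i^2\Big|_\infty^{1/2}
\]
with an absolute constant $K_G$. Taking $a_i=\lambda_ix_i$ and $b_i=y_i$, we get
$|\xi|_\pi\leq K_G|\xi|_\e$ in $\ell_\infty$. Now apply Proposition
\ref{prop-positive}.
\end{proof}

\section{Failure of $\M$-Approximation}

We first separate the norms on multivectors. The following lemma is a quantitative
alternating analogue of the theorem in \cite{Jo}. Its proof uses the classical
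random choice of signs.

\begin{lemma}\label{lem-gap}
Let $X$ be infinite dimensional and let $n\geq k\geq2$. There are an $n$-dimensional
subspace $E\subset X$ and $\xi\in\Lambda^kE$ with $|\xi|_\e=1$ and
$|\xi|_*\geq c_k\,n^{k/2-1}$, where $|\xi|_*$ is computed in $X$ and $c_k>0$ depends
only on $k$.
\end{lemma}

\begin{proof}
By Dvoretzky's theorem there is an $n$-dimensional subspace $E$ with a Euclidean norm
satisfying $|x|_2\leq\|x\|\leq2|x|_2$. By the Kadec--Snobar theorem there is a
projection $P\colon X\to E$ with $\|P\|\leq\sqrt n$. (See \cite{TJ} for both results.)
Let $(e_i)$ be an orthonormal basis of $E$, and put
\[
\zeta=\sum_{i_1<\dots<i_k}\pm\,e_{i_1}\wedge\dots\wedge e_{i_k}
\]
with independent uniform signs. Let $\omega(v_1,\dots,v_k)$ be the Euclidean inner
product of $\zeta$ and $v_1\wedge\dots\wedge v_k$.

For fixed Euclidean unit vectors $v_i$, Hoeffding's inequality shows that
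$|\omega(v_1,\dots,v_k)|>t$ with probability at most $2e^{-t^2/2}$. The unit sphere
has a $1/(2k)$-net with at most $(1+4k)^n$ points, and $\|\omega\|$ is at most twice
the maximum of $|\omega|$ over $k$-tuples from the net. Hence some choice of signs
gives $\|\omega\|\leq C_k\sqrt n$ on $(E,|\cdot|_2)$.

A functional of norm $1$ on $X$ has Euclidean norm at most $2$ on $E$, so
$|\zeta|_\e\leq2^kC_k\sqrt n$. The map $F=n^{-1/2}P\colon X\to(E,|\cdot|_2)$ has norm
at most $1$, so
\[
|\zeta|_*\geq\frac{\omega(F\zeta)}{\|\omega\|}
\geq\frac{n^{-k/2}}{C_k\sqrt n}\binom nk .
\]
Take $\xi=\zeta/|\zeta|_\e$.
\end{proof}

To turn multivectors into currents, let $E\subset X$ have dimension $n$ and let
$\xi\in\Lambda^mE$ with $|\xi|_\e=1$. Let $\rho$ be the multiple of $(1-\|x\|)_+$ that
has integral $1$ over $E$, and put $A_\xi=\qq{\rho\,\xi}$. The integral of
$(1-\|x\|)_+$ is $1/(n+1)$ times the volume of the unit ball of $E$, so
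$\int\|d\rho\|=n+1$. Integration by parts gives
\[
\partial A_\xi(f,\pi_1,\dots,\pi_{m-1})
=-\int_Ef\,\langle\xi,d\rho\wedge d\pi_1\wedge\dots\wedge d\pi_{m-1}\rangle\,dx.
\]
Thus $A_\xi$ is a normal current supported in the unit ball of $E$, and
\begin{equation}\label{eq-A}
\M(A_\xi)=1,\qquad\M(\partial A_\xi)\leq n+1,\qquad
A_\xi(\omega,F)=m!\,\omega(F\xi)
\end{equation}
whenever $F$ is linear and $\omega$ is constant and alternating.

\begin{lemma}\label{lem-BS}
Let $\mathbf G$ be either $\M^*$ or $\F^*$. Suppose that for each $j\geq1$ there is a
nonzero cycle $T_j\in\Nc{k}(X)$ with $\spt(T_j)\subset B(0,1/j)$ and
$\mathbf G(T_j)\geq j\,\M(T_j)$. Then some cycle $T\in\Nc{k}(X)$ has
$\mathbf G(T)=\infty$.
\end{lemma}

\begin{proof}
The set $K=\{0\}\cup\bigcup_j\spt(T_j)$ is compact, and the $k$-cycles supported in
$K$ form a Banach space under $\M$. On this space $\mathbf G$ is the supremum of a
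symmetric family of bounded linear functionals. If it were finite everywhere, the
uniform boundedness principle would give $\mathbf G\leq C\,\M$.
\end{proof}

\begin{proposition}\label{prop-negative}
Let $k\geq2$, and suppose that $|\xi|_*/|\xi|_\e$ is unbounded on
$\Lambda^kX\setminus\{0\}$. Then some cycle in $\Nc{k}(X)$ is not $\M$-approximable
in $X$.
\end{proposition}

\begin{proof}
The hypothesis forces $X$ to be infinite dimensional. Fix $j\geq1$. Choose a finite
dimensional subspace $E$, an element $\xi\in\Lambda^kE$ with $|\xi|_\e=1$, a linear
map $F$ of norm at most $1$ from $X$ to a finite dimensional space, and an
alternating form $\omega$ on that space, such that $\|\omega\|\leq1$ and
$\omega(F\xi)>3j$. Choose $e\in X$ and $l\in X^*$ with $l(e)=1$ and $l|_E=0$.

For $h>0$ let $\psi(x)=x+he$, and let $H$ be the affine homotopy operator from the
identity to $\psi$. Then
\[
T=\psi_\#A_\xi-A_\xi-H\partial A_\xi=\partial HA_\xi
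\]
is a cycle, and $\M(H\partial A_\xi)=O(h)$ as $h\to0$. Let $f$ be the truncation of
$l/h$ to $[0,1]$. It equals $0$ on $E$ and $1$ on $\psi(E)$. By \eqref{eq-mass} and
\eqref{eq-A},
\[
T(f\omega,F)=k!\,\omega(F\xi)+O(h),\qquad\M(T)\leq2+O(h).
\]
So $\M^*(T)>j\,\M(T)$ for small $h$. A dilation by $s>0$ multiplies both sides by
$s^k$, and hence we may arrange that $\spt(T)\subset B(0,1/j)$. Lemmas \ref{lem-BS}
and \ref{lem-test} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-Banach}]
Part (1) follows from Lemma \ref{lem-gap} and Proposition \ref{prop-negative}, since
$k/2-1>0$.

For (2), let $(h_{ab})$ be an $n\times n$ Hadamard matrix, and consider in
$\ell_p^{2n}$
\[
\xi=\sum_{a,b}h_{ab}\,e_a\wedge e_{n+b},\qquad
\omega=\sum_{a,b}h_{ab}\,e_a^*\wedge e_{n+b}^* .
\]
Then $\omega(\xi)=n^2$. Applying \eqref{eq-Hadamard} with the exponent
$\max\{p,p'\}$ gives $|\xi|_\e\|\omega\|\leq4n^{3/2}$. Hence
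$|\xi|_\pi\geq\frac14\sqrt n\,|\xi|_\e$ in $\ell_p^{2n}$. The uniformly bounded
embeddings and projections turn this into $|\xi|_*\geq c\sqrt n\,|\xi|_\e$ in $X$,
with $c>0$ independent of $n$. So Proposition \ref{prop-negative} applies.

For (3), apply Lemma \ref{lem-gap} in degree $k+1$. It gives $\xi\in\Lambda^{k+1}E$
with $\dim E=n$ and $|\xi|_\e=1$, together with a linear map $F$ and an alternating
form $\omega$, both of norm at most $1$, such that
$\omega(F\xi)\geq c\,n^{(k-1)/2}$. Here $c>0$ depends only on $k$. Let $\chi(y)$ be
the truncation of $2-\|y\|$ to $[0,1]$, and put
\[
\omega'(y)(v_1,\dots,v_k)=\chi(y)\,\omega(F(y),v_1,\dots,v_k).
\]
Then $\sup\|\omega'\|\leq2$ and $\Lip(\omega')\leq3$. Let $T_j$ be the image of
$\partial A_\xi$ under dilation by $1/j$. As $\chi=1$ on the unit ball, \eqref{eq-A}
yields
\[
T_j(\omega',F)=j^{-k-1}(k+1)!\,\omega(F\xi),\qquad\M(T_j)\leq j^{-k}(n+1).
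\]
Since $(k-1)/2>1$, we can choose $n$ so large that $\F^*(T_j)\geq j\,\M(T_j)$. Now
apply Lemmas \ref{lem-BS} and \ref{lem-test}.
\end{proof}

\begin{corollary}\label{cor-criterion}
Let $k\geq2$ and let $X$ have the bounded approximation property. All currents in
$\Nc{k}(X)$ are $\M$-approximable in $X$ if and only if $|\cdot|_\e$ and
$|\cdot|_\pi$ are equivalent on $\Lambda^kX$.
\end{corollary}

\begin{proof}
One direction is Proposition \ref{prop-positive}, because $\F$-convergence implies
weak convergence. For the other, let $u$ be a finite rank operator on $X$ with
$\|u\|\leq\lambda$. Then $|u\xi|_\pi\leq\lambda^k|\xi|_*$. Letting $u$ tend to the
identity gives $|\xi|_\pi\leq\lambda^k|\xi|_*$. So Proposition \ref{prop-negative}
applies when the two norms are not equivalent.
\end{proof}

\section{Purely Non-Flat Cycles}

We now prove Theorem \ref{thm-main}. Fix $k\geq2$. Let $p=2$ if $X=\ell_2$, and let
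$p=\infty$ if $X=c_0$. For $j\geq1$ define the rational numbers
\begin{equation}\label{eq-parameters}
n_j=64^j,\qquad r_j=2^{-j}n_j^{-1/p},\qquad t_j=2^{-j}r_j^{-2}n_j^{-1/p}.
\end{equation}

\subsection{The Tower}

Split the positive integers into consecutive blocks $A_1,B_1,A_2,B_2,\dots$ with
$|A_j|=|B_j|=n_j$, and let $I_N=\bigcup_{j\leq N}(A_j\cup B_j)$. For each $j$ choose a
Hadamard matrix $(h_{ab})_{a\in A_j,\,b\in B_j}$. For $a<b$ put
\[
\tau_{ab}=\begin{cases}
t_jh_{ab}&\text{if $a\in A_j$ and $b\in B_j$ for some $j$},\\
0&\text{otherwise.}
\end{cases}
\]
For a constant form $\gamma=\sum_{a<b}\gamma_{ab}\,dx_a\wedge dx_b$ with finitely many
terms, we write
\[
\tau(\gamma)=\sum_{a<b}\tau_{ab}\gamma_{ab},\qquad
L_\gamma(y,x)=\sum_{a<b}\gamma_{ab}\,y_ax_b .
\]
Since $\tau$ is rational, there are finite sets $\Gamma_1\subset\Gamma_2\subset\cdots$
of such forms with integer coefficients, such that $\Gamma_N$ spans the space of all
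$\gamma$ in the variables $(x_a)_{a\in I_N}$ with $\tau(\gamma)=0$. Put
$\Gamma=\bigcup_N\Gamma_N$.

Let $\bbT=\R/\bbZ$. Let $Q_N$ be the quotient of
$\R^{I_N}\times\bbT^{\Gamma_N}\times\bbT^{k-2}$ by the action of $\bbZ^{I_N}$ given by
\[
\nu\cdot(x,z,w)=\big(x+\nu,\ (z_\gamma+L_\gamma(\nu,x))_{\gamma},\ w\big).
\]
This is an action because $L_\gamma$ takes integer values on integer vectors. The
quotient is a closed manifold, and Lebesgue measure induces a probability measure
$\mu$ on it. The $1$-forms
\[
dx_a,\qquad\theta_\gamma=dz_\gamma-\sum_{a<b}\gamma_{ab}\,x_a\,dx_b,\qquad dw_i
\]
are invariant and form a coframe of $Q_N$, with $d\theta_\gamma=-\gamma$. The dual frame
consists of
\[
V_a=\partial_{x_a}+\sum_{\gamma\in\Gamma_N}L_\gamma(x,e_a)\,\partial_{z_\gamma},\qquad
\partial_{z_\gamma},\qquad W_i=\partial_{w_i}.
\]
These fields preserve $\mu$, and the $W_i$ commute with all of them. For $a<b$ we have
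$[V_a,V_b]=\sum_\gamma\gamma_{ab}\,\partial_{z_\gamma}$. Summing over indices in $I_N$,
we get
\begin{equation}\label{eq-bracket}
\sum_{a<b}\tau_{ab}[V_a,V_b]
=\sum_{\gamma\in\Gamma_N}\tau(\gamma)\,\partial_{z_\gamma}=0.
\end{equation}

Forgetting variables gives maps $Q_{N+1}\to Q_N$. Let $Q$ be the inverse limit, which is
compact. We call a function or form on $Q$ \textit{smooth} if it is pulled back from a
smooth one on some $Q_N$. The measures, forms and fields above are compatible with the
projections, and $V_a$ annihilates the functions on $Q_N$ when $a\notin I_N$. We write
$dw=dw_1\wedge\dots\wedge dw_{k-2}$, with $dw=1$ if $k=2$. We also fix a constant
$2$-form $\beta$ in the variables $x_a$ with $\tau(\beta)=1$.

\subsection{The Embedding}

We need functions that oscillate much faster along the fibers than along the fields
$V_a$.

\begin{lemma}\label{lem-osc}
Let $\gamma\in\Gamma_N$. For every integer $K\geq1$ there are smooth functions
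$\psi_s\colon Q_N\to\mathbb C$, $s\in\{0,1\}^{I_N}$, such that $\max_s|\psi_s|=1$
everywhere and
\[
d\psi_s=4\pi iK^2\psi_s\,\theta_\gamma+\sum_{a\in I_N}(V_a\psi_s)\,dx_a,\qquad
|V_a\psi_s|\leq CK,
\]
where $C$ does not depend on $K$.
\end{lemma}

\begin{proof}
Let $\chi\colon\R^{I_N}\to[0,1]$ be smooth, supported in $(-\frac12,\frac12)^{I_N}$, and
equal to $1$ on $[-\frac14,\frac14]^{I_N}$. Put
\[
\psi_s=\sum_{y\in K^{-1}(\bbZ^{I_N}+s/2)}
\chi\big(K(x-y)\big)\exp\big(4\pi iK^2(z_\gamma-L_\gamma(y,x))\big).
\]
If we act by $\nu$ and replace $y$ by $y+\nu$, then $z_\gamma-L_\gamma(y,x)$ changes by
$-L_\gamma(y+\nu,\nu)\in(2K)^{-1}\bbZ$. So $\psi_s$ is well defined on $Q_N$.

At each point at most one term of the sum is nonzero, and for a suitable $s$ one term has
modulus $1$. On the support of the term indexed by $y$,
\[
V_a\big(z_\gamma-L_\gamma(y,x)\big)=L_\gamma(x-y,e_a)=O(1/K).
\]
This gives the bound on $V_a\psi_s$. The formula for $d\psi_s$ is its expansion in the
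coframe.
\end{proof}

For each $\gamma\in\Gamma$ we use this lemma with the least $N$ such that
$\gamma\in\Gamma_N$. Choose a sequence $(\varphi_l)_{l\geq1}$ of smooth real functions on
$Q$ that satisfies
\begin{equation}\label{eq-small}
|\varphi_l|\leq2^{-l},\qquad|W_i\varphi_l|\leq2^{-l},\qquad
|V_a\varphi_l|\leq2^{-l}r_j/n_j\quad(a\in A_j\cup B_j)
\end{equation}
and contains
\begin{itemize}
\item[(i)] for every $N$, the components of a smooth embedding of $Q_N$ into a Euclidean
space;
\item[(ii)] for every $\gamma\in\Gamma$ and for infinitely many $K$, the real and imaginary
parts of all the functions $K^{-3/2}\psi_s$.
\end{itemize}
Such a sequence is built by appending countably many finite batches, one at a time. For
each batch, \eqref{eq-small} imposes only finitely many nontrivial bounds. In case (i) we
meet them by scaling the embedding. In case (ii) we meet them by taking $K$ large, since the
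quantities to be bounded are $O(K^{-1/2})$.

Let $\Phi\colon Q\to X$ be the map whose coordinates, in some fixed order, are the
$\varphi_l$ and the functions
\[
u_a=r_j\cos(2\pi x_a),\qquad v_a=r_j\sin(2\pi x_a)\qquad(a\in A_j\cup B_j,\ j\geq1).
\]
For fixed $j$, the latter coordinates form a vector of norm at most
$(2n_j)^{1/p}r_j\leq2^{1-j}$. Let $\pr_m$ be the projection of $X$ onto its first $m$
coordinates. Then $\Phi_m=\pr_m\circ\,\Phi$ converges uniformly to $\Phi$, so $\Phi$ is
continuous. It is injective by (i). We define
\[
Z=\Phi(Q)
\]
and identify $Q$ with $Z$.

By (i), every smooth function on $Z$ is the restriction of a compactly supported smooth
function of finitely many coordinates of $X$. In particular it is Lipschitz. Every smooth
$m$-form $\alpha$ is a finite sum of terms $f\,dg_1\wedge\dots\wedge dg_m$ with smooth $f$
and $g_i$. For an $m$-current $S$ in $Z$, let $S(\alpha)$ be the corresponding sum of the
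numbers $S(f,g_1,\dots,g_m)$. A partition of unity on $Q_N$, locality and the rules in (a)
show that this does not depend on the representation. We have
$\partial S(\alpha)=S(d\alpha)$ for smooth $(m-1)$-forms $\alpha$. We extend $S$ to complex
forms by linearity.

\subsection{The Normal Currents on $Z$}

\begin{lemma}\label{lem-exists}
There is a normal $k$-cycle $T$ in $Z$ with $T(\beta\wedge dw)=1$. It is the weak limit of
cycles of bounded mass, each lying in a finite dimensional subspace of $X$, whose supports
lie in a fixed compact set.
\end{lemma}

\begin{proof}
On $Q_N$ consider the $k$-vector field
\[
\sigma=\sum_{a<b}\tau_{ab}\,V_a\wedge V_b\wedge W_1\wedge\dots\wedge W_{k-2}.
\]
For a smooth $(k-1)$-form $\alpha$, expand $\langle\sigma,d\alpha\rangle$ by the invariant
formula for the exterior derivative. The terms that are derivatives along $V_a$, $V_b$ or
$W_i$ have integral zero, because these fields preserve $\mu$. The bracket terms cancel by
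\eqref{eq-bracket}. So $\alpha\mapsto\int\langle\sigma,\alpha\rangle\,d\mu$ is a normal
cycle on $Q_N$.

The map $\Phi_m$ factors through a smooth map on some $Q_N$. Let $T_m$ be the push-forward
of this cycle, so that
\[
T_m(f,\pi_1,\dots,\pi_k)
=\int(f\circ\Phi_m)\,\langle\sigma,dg_1\wedge\dots\wedge dg_k\rangle\,d\mu,
\qquad g_i=\pi_i\circ\Phi_m .
\]
To estimate the mass, let the $\pi_i$ be $1$-Lipschitz. If $\lambda$ is a vector indexed by
$A_j$ or by $B_j$, then \eqref{eq-small} gives
\[
\Big\|\sum_a\lambda_aV_a\Phi_m\Big\|
\leq2\pi r_j|\lambda|_p+\frac{r_j}{n_j}|\lambda|_1\leq8r_j|\lambda|_p .
\]
So wherever $g_i$ is differentiable, the vectors $(V_ag_i)_{a\in A_j}$ and
$(V_bg_i)_{b\in B_j}$ have $\ell_{p'}$-norm at most $8r_j$. By \eqref{eq-Hadamard} and
\eqref{eq-parameters},
\[
\Big|\sum_{a<b}\tau_{ab}\,V_ag_i\,V_bg_{i'}\Big|
\leq64\sum_jt_jr_j^2n_j^{1/p}\leq64
\]
almost everywhere. The derivatives of the $g_i$ along the fields $W_1,\dots,W_{k-2}$ are
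bounded by $1$. Expanding the determinant, we conclude that $\M(T_m)\leq64\,k!$.

Since $\Phi_m\to\Phi$ uniformly, the set $Z\cup\bigcup_m\Phi_m(Q)$ is compact. By (b), a
subsequence of $(T_m)$ converges weakly to a normal cycle $T$, which is supported in $Z$.
If $f$ and the $\pi_i$ depend on finitely many coordinates, then
$T_m(f,\pi_1,\dots,\pi_k)$ is independent of $m$ for large $m$. Hence
$T(\alpha)=\int\langle\sigma,\alpha\rangle\,d\mu$ for all smooth $k$-forms $\alpha$. In
particular $T(\beta\wedge dw)=\tau(\beta)=1$.
\end{proof}

The next lemma shows that all normal $k$-currents in $Z$ point in the direction of this
one. Its first step adapts to our embedding the vanishing of currents on vertical forms
proved in \cite{Wi} for Carnot groups.

\begin{lemma}\label{lem-rigid}
Let $S$ be a nonzero normal $k$-current in $Z$. There is a smooth function $g$ such that
\[
S(g\,\gamma\wedge dw)=\tau(\gamma)
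\]
for every constant $2$-form $\gamma$ in finitely many of the variables $x_a$.
\end{lemma}

\begin{proof}
We first show that every current $U$ in $Z$ of dimension $m\geq1$ satisfies
\begin{equation}\label{eq-horizontal}
U(\theta_\gamma\wedge\alpha)=0
\end{equation}
for all $\gamma\in\Gamma$ and all smooth $(m-1)$-forms $\alpha$. Take $K$ as in (ii) and put
$f_s=\overline{\psi_s}/\sum_{s'}|\psi_{s'}|^2$. Then $|f_s|\leq1$ and $\sum_sf_s\psi_s=1$, so
Lemma \ref{lem-osc} gives
\[
4\pi iK^2\,\theta_\gamma=\sum_sf_s\Big(d\psi_s-\sum_a(V_a\psi_s)\,dx_a\Big).
\]
The number of terms does not depend on $K$. The real and imaginary parts of
$K^{-3/2}\psi_s$ are coordinates of $X$, so those of $\psi_s$ are $K^{3/2}$-Lipschitz on $Z$.
By \eqref{eq-mass},
\[
K^2\,|U(\theta_\gamma\wedge\alpha)|\leq C\,(K^{3/2}+K)\,\M(U),
\]
where $C$ depends on $\gamma$ and $\alpha$ but not on $K$. Letting $K\to\infty$ proves
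\eqref{eq-horizontal}.

We apply \eqref{eq-horizontal} to $S$ and to $\partial S$, which has dimension $k-1\geq1$.
For $\gamma\in\Gamma$ and any smooth $(k-2)$-form $\alpha$,
\[
-S(\gamma\wedge\alpha)=S(d\theta_\gamma\wedge\alpha)
=\partial S(\theta_\gamma\wedge\alpha)+S(\theta_\gamma\wedge d\alpha)=0.
\]
For an arbitrary constant $2$-form $\gamma$ in the variables $x_a$, the form
$\gamma-\tau(\gamma)\beta$ lies in the span of $\Gamma$. Therefore
\begin{equation}\label{eq-direction}
S(\gamma\wedge\alpha)=\tau(\gamma)\,S(\beta\wedge\alpha).
\end{equation}
It remains to find a smooth $g$ with $S(g\,\beta\wedge dw)\neq0$, and then to rescale it.

Suppose there is no such $g$. Expand a smooth $k$-form in the coframe. Terms that contain some
$\theta_\gamma$ are annihilated by $S$, by \eqref{eq-horizontal}. Every other term contains at
least two factors $dx_a$. If it contains three, then two of them form a pair $a<b$ with
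$\tau_{ab}=0$, because the pairs with $\tau_{ab}\neq0$ form a bipartite graph. Such a term is
annihilated by \eqref{eq-direction}. If it contains exactly two, it has the form
$g\,dx_a\wedge dx_b\wedge dw$ and is annihilated by \eqref{eq-direction} and our assumption.

So $S$ vanishes on all smooth forms. By mollification, $(\pr_m)_\#S=0$ for every $m$. The maps
$\pr_m$ are $1$-Lipschitz and converge pointwise to the identity, so (a) gives $S=0$. This is a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The form $\beta\wedge dw$ is closed, so the cycle of Lemma \ref{lem-exists} is not a boundary in
$Z$. This proves (1).

For the remaining assertions, let $Y=\ell_2$ if $p=2$, and let $Y$ be any complete metric space
containing $Z$ if $p=\infty$. Let $S$ be a nonzero normal $k$-current supported in $Z$. By Lemma
\ref{lem-test} it suffices to show that $\F^*(S)=\infty$ in $Y$.

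Take $g$ from Lemma \ref{lem-rigid} and write
\[
g\,dw=\sum_{m=1}^qg_m\,dg_{m,3}\wedge\dots\wedge dg_{m,k}
\]
with smooth functions on $Z$. For $k=2$ this means $q=1$ and $g_1=g$. After rescaling and
extending by McShane's theorem, we may assume that the $g_m$ are bounded Lipschitz functions on
$Y$ and that the $g_{m,i}$ are $1$-Lipschitz on $Y$. In what follows, $C$ and $c$ are positive
constants that may depend on these choices but not on $j$.

Fix $j$. Let $E=(\ell_p^{n_j})^4\oplus\ell_\infty^{q(k-2)}$, normed by the maximum of the norms
of the five summands, and let
\[
F=\big((u_a)_{a\in A_j},(v_a)_{a\in A_j},(u_b)_{b\in B_j},(v_b)_{b\in B_j},
(g_{m,i})_{m,i}\big)\colon Y\to E.
\]
If $p=2$, the functions $u_a$ and $v_a$ are coordinates of $Y$. If $p=\infty$, we extend each of
them from $Z$ to a $1$-Lipschitz function on $Y$. In both cases $F$ is $1$-Lipschitz. We denote
the corresponding coordinate functionals on $E$ by $\hat u_a$, $\hat v_a$ and $\hat g_{m,i}$.

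For $a\in A_j\cup B_j$ let $c_a$ and $s_a$ be the truncations of $u_a/r_j$ and $v_a/r_j$ to
$[-1,1]$. They are $r_j^{-1}$-Lipschitz on $Y$, and on $Z$ they satisfy
\begin{equation}\label{eq-angle}
c_a\,dv_a-s_a\,du_a=2\pi r_j\,dx_a .
\end{equation}
For $y\in Y$ put $\eta_a^y=c_a(y)\hat v_a-s_a(y)\hat u_a\in E^*$. For $e_1,\dots,e_k\in E$ define
\[
\omega(y)(e_1,\dots,e_k)
=\Big(\sum_{a\in A_j,\,b\in B_j}h_{ab}\,\eta_a^y(e_1)\,\eta_b^y(e_2)\Big)
\sum_{m=1}^qg_m(y)\prod_{i=3}^k\hat g_{m,i}(e_i).
\]
For a unit vector $e\in E$, the map $y\mapsto(\eta_a^y(e))_{a\in A_j}$ into $\ell_p^{n_j}$ is
bounded by $2$ and is $2r_j^{-1}$-Lipschitz. The same holds for $B_j$. Since $r_j\leq1$, the
second estimate in \eqref{eq-Hadamard} gives
\[
\sup\|\omega\|+\Lip(\omega)\leq C\,r_j^{-1}n_j^{3/2-2/p}.
\]
On the other hand, the form $\gamma_j=\sum_{a\in A_j,\,b\in B_j}h_{ab}\,dx_a\wedge dx_b$ has
$\tau(\gamma_j)=t_jn_j^2$. By \eqref{eq-angle} and Lemma \ref{lem-rigid},
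\[
S(\omega,F)=(2\pi r_j)^2\,S(g\,\gamma_j\wedge dw)=4\pi^2r_j^2\,t_j\,n_j^2 .
\]
Dividing and inserting \eqref{eq-parameters}, we find
\[
\F^*(S)\geq c\,r_j^3\,t_j\,n_j^{1/2+2/p}=c\,4^{-j}n_j^{1/2}=c\,2^j .
\]
As $j$ is arbitrary, $\F^*(S)=\infty$.
\end{proof}

\begin{corollary}\label{cor-compactness}
For every $k\geq2$ there is a sequence of nuclear $k$-cycles in $\ell_2$, with bounded masses and
supports in a fixed compact set, whose weak limit exists and is not nuclear.
\end{corollary}

\begin{proof}
By Theorem A in \cite{BD}, a metric current in $\R^n$ is nuclear if the associated classical
current is a flat chain. Nuclearity is preserved by Lipschitz push-forwards. So the finite
dimensional cycles of Lemma \ref{lem-exists} are nuclear. Their limit is not, by Theorem
\ref{thm-main}.
\end{proof}

\end{document}
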